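\documentclass[a4paper,12pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newcommand{\Dir}{\mathcal D}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\artanh}{artanh}
\title{Irrationality of multiple Ap\'ery-like sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the multiple Ap\'ery-like sum
$\sigma(2,1)=\frac{11}{9}\zeta(3)-\frac{\pi}{\sqrt3}L(2,\chi_{-3})$
is irrational, which answers a question of Akhilesh for this number. More precisely, each of the families $1,\sigma(1),\sigma(2,1)$ and $1,\sigma(1),\sigma(1,1),\sigma(1,1,1)$ is linearly independent over $\bf Q$, with a finite exponent of linear independence. Hence all Ap\'ery-like sums of weight $1$, $2$ or $3$ are irrational, except possibly $\sigma(3)$. The proofs use determinants of Taylor coefficients of a function of two variables built from iterated integrals.
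\end{abstract}

\section*{Introduction}

The {\it multiple Ap\'ery-like sum} attached to a non-empty sequence ${\bf a}=(a_1,\ldots,a_r)$ of positive integers is
\begin{equation}
\sigma({\bf a})=\sum_{n_1>\ldots>n_r>0}\binom{2n_1}{n_1}^{-1}n_1^{-a_1}\ldots n_r^{-a_r}.
\end{equation}
Its weight is $a_1+\ldots+a_r$. P.~Akhilesh \cite{Ak} proved that every multiple zeta value is an integral combination of such sums. The first two cases are Euler's formula $\zeta(2)=3\sigma(2)$ and the formula $\zeta(3)=2\sigma(3)+3\sigma(2,1)$, in which
\begin{equation}
\sigma(2,1)=\sum_{n\geqslant2}\frac{1+\frac12+\ldots+\frac1{n-1}}{n^2\binom{2n}{n}}
=\frac{11}{9}\,\zeta(3)-\frac{\pi}{\sqrt3}\,L(2,\chi_{-3}).
\end{equation}
By Ap\'ery's theorem \cite{Ap}, at least one of $\sigma(3)$ and $\sigma(2,1)$ is irrational. Akhilesh asked whether each of them can be proved irrational, and then whether $1,\sigma(3),\sigma(2,1)$ can be proved linearly independent (\cite{Ak}, Section 3.3, b), Remark 3). Our main result settles the case of $\sigma(2,1)$. Recall that $\sigma(1)=\pi/(3\sqrt3)$.

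\begin{thm}\label{T1}
The numbers $1,\sigma(1),\sigma(2,1)$ are linearly independent over $\bf Q$. Moreover, there is a constant $C$ such that, for $H\geqslant2$, every non-trivial linear combination of them with integer coefficients in $[-H,H]$ has absolute value at least $H^{-C}$.
\end{thm}

In particular $\sigma(2,1)$ is neither rational nor a Liouville number. An easier case of the same construction gives:

\begin{thm}\label{T2}
The same conclusions hold for $1,\sigma(1),\sigma(1,1),\sigma(1,1,1)$.
\end{thm}

Since $\sigma(2)=\pi^2/18$ and $\sigma(1,2)=\pi^3/(162\sqrt3)$ (\cite{Ak}, Section 2.6), we obtain:

\begin{cor}
The six Ap\'ery-like sums of weight $1$, $2$ or $3$ other than $\sigma(3)$ are irrational.
\end{cor}

We have not been able to treat $\sigma(3)$; the obstacle is described at the end of the paper. As far as we know, the only individual sums $\sigma({\bf a})$ previously known to be irrational were algebraic multiples of powers of $\pi$.

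Let us describe the closest earlier work. F.~Calegari, V.~Dimitrov and Y.~Tang \cite{CDT} proved the linear independence of $1,\zeta(2),L(2,\chi_{-3})$. Irrationality criteria based on large determinants were given by W.~Zudilin \cite{Zu} and F.~Brown \cite{Br}. Fauzan \cite{Fa} proved the irrationality of $\zeta(5)$ by estimating the denominator of a Hankel determinant as a whole, prime by prime. Related methods gave the irrationality of Catalan's constant \cite{OA} and the linear independence of $1,\zeta(3),\zeta(4)$ \cite{La}. For multiple polylogarithms of higher depth, Pad\'e-type constructions give results at points close to the origin \cite{Ka,Le}. None of these results covers $\sigma(2,1)$.

We take from \cite{Zu,Fa} the strategy of comparing the size and the denominator of a determinant of order $n$ on the scale $e^{n^2}$. Our matrix, defined in Section \ref{s1}, is not a Hankel matrix. Its entries are the Taylor coefficients of a kernel $K(t,u)$, of the kind called integrable in \cite{IIKS}, whose two variables are placed at the two ends of the path of integration. In Section \ref{s2} we bound the denominators of its minors. Here it matters that the series $\sum 3^i/\big((2i+1)\binom{2i}{i}\big)$ has sum $0$ in ${\bf Q}_3$. In Section \ref{s3} we bound its corank by a Wronskian argument in the manner of Shidlovskii \cite{Sh}; non-zero minors are also used in place of full determinants in \cite{Da}. In Section \ref{s4} we bound the minors from above. For Theorem \ref{T1}, we write them as integrals of chains of Cauchy determinants, like those of \cite{BGS,BB}, and apply Onsager's smearing argument \cite{On} with explicit test functions. The theorems are deduced in Section \ref{s5}.

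\section{The kernel attached to a linear form}\label{s1}

\subsection{Notations}

Let $\lambda_0,\ldots,\lambda_4$ be integers in $[-H,H]$, with $H\geqslant2$ and $(\lambda_1,\ldots,\lambda_4)\neq0$. Put
$$\xi=\lambda_1\sigma(1)+\lambda_2\sigma(1,1)+\lambda_3\sigma(1,1,1)+\lambda_4\sigma(2,1).$$
We have to bound $|\lambda_0+\xi|$ from below in two cases:
$$\text{{\it case} I: }\lambda_2=\lambda_3=0,\qquad\qquad\text{{\it case} II: }\lambda_4=0.$$
The letter $C$ denotes various absolute constants. All estimates are uniform in the $\lambda_i$. We write $x_+=\max(x,0)$ and
$$I_+=[1,+\infty),\quad I_-=(-\infty,0],\quad\Omega_+={\bf C}-I_+,\quad\Omega=\Omega_+-I_-.$$
Let $\ell(t)=-\log(1-t)$ on $\Omega_+$, and
$$P(t,X)=\frac{\lambda_1+\lambda_2X+\lambda_3X^2/2}{1-t}+\frac{\lambda_4X^2}{2t}.$$
By \cite{Ak}, Theorem 1, we have $\sigma({\bf a})=\int_0^{1/4}(1-4t)^{-1/2}\,d{\rm Li}_{\bf a}(t)$, where ${\rm Li}_{\bf a}$ is the multiple polylogarithm. Since ${\rm Li}_{1,\ldots,1}=\ell^r/r!$ in depth $r$ and $d{\rm Li}_{2,1}=\ell^2dt/(2t)$, this gives
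\begin{equation}
\xi=\int_0^{1/4}\frac{P(t,\ell(t))}{\sqrt{1-4t}}\,dt.
\end{equation}

\subsection{Definition of the kernel}\label{s12}

With $x_r=\frac14+(t-\frac14)r^2$, put
\begin{equation}\label{Gamma}
\Gamma(t,X)=\frac1{\sqrt{1-4t}}\int_t^{1/4}\frac{P(x,\ell(x)+X)}{\sqrt{1-4x}}\,dx
=\frac12\int_0^1P(x_r,\ell(x_r)+X)\,dr,
\end{equation}
and write $\Gamma(t,X)=G(t)+X\Gamma_1(t)+\frac12X^2\Gamma_2(t)$. The last integral shows that $\Gamma$ is holomorphic on $\Omega$, in particular at $t=\frac14$. As $\ell(0)=0$, it also shows that $G$ and $\Gamma_1$ are holomorphic on $\Omega_+$. In case II, so is $\Gamma_2$. We have $G(0)=\xi$.

The function $\gamma=\Gamma(\cdot,X)$ satisfies
\begin{equation}\label{ode}
(1-4t)\gamma'-2\gamma=-P(t,\ell(t)+X).
\end{equation}
The solutions of (\ref{ode}) can be continued along every path which avoids $0,\frac14,1$. In sectors at $0$, $1$ and $\infty$ they are $O(\Lambda^3)$, where $\Lambda(t)=1+\big|\log|t|\big|+\big|\log|1-t|\big|$.

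Our kernel is
\begin{equation}
K(t,u)=\frac{G(t)-\Gamma(u,\ell(t)-\ell(u))}{t-u}.
\end{equation}
Its numerator vanishes for $t=u$. It is therefore holomorphic on $\Omega_+\times\Omega$, and on $\Omega_+\times\Omega_+$ in case II.

We use at $u=\frac14$ the coordinate $s$ given by $u=1/(4+s)$, and we put
\begin{equation}\label{k}
k(t,s)=-uK(t,u)=\frac{G(t)-\Gamma(u,\ell(t)-\ell(u))}{1-4t-st}=\sum_{j,i\geqslant0}k_{j,i}\,t^js^i.
\end{equation}
Let $k^*=\sum k^*_{j,i}t^js^i$ be obtained by replacing the term $G(t)$ in (\ref{k}) by
\begin{equation}\label{Gstar}
G^*(t)=G(t)-\frac{\lambda_0+\xi}{\sqrt{1-4t}}
=\frac{-1}{\sqrt{1-4t}}\Big(\lambda_0+\int_0^t\frac{P(x,\ell(x))}{\sqrt{1-4x}}\,dx\Big).
\end{equation}
We shall study the matrices
$$M_n=(k_{j,i})_{0\leqslant j,i<n},\qquad M_n^*=(k^*_{j,i})_{0\leqslant j,i<n}.$$
The entries of $M_n^*-M_n$ have absolute value at most $C^n|\lambda_0+\xi|$.

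\subsection{Rationality of the matrix $M_n^*$}

Put $Q(s)=\sqrt{s(s+4)}$ and $\I f=Q^{-1}\int_0^sfQ^{-1}ds$. The function $g=\I f$ satisfies $s(s+4)g'+(s+2)g=f$. On Taylor coefficients this reads $(4i+2)g_i+ig_{i-1}=f_i$, so that
\begin{equation}\label{Icoef}
(\I f)_i=\frac{1}{2(2i+1)\binom{2i}{i}}\sum_{l=0}^i(-1)^{i-l}\binom{2l}{l}f_l.
\end{equation}
We define elements of ${\bf Q}[[s]]$ by
$$Y_1=\I(1),\quad Z_1=\I\Big(\frac1{s+3}\Big),\quad
Y_{m+1}=\I\Big(\frac{sY_m}{s+3}\Big),\quad Z_{m+1}=\I\Big(\frac{sZ_m}{s+3}\Big).$$

\begin{lem}\label{L1}
With $\ell=\ell(t)$, the series $(1-4t-st)\,k^*(t,s)$ is equal to
$$G^*(t)-(4+s)\Big(\lambda_1Z_1+\lambda_2(Z_2+\ell Z_1)+\lambda_3\big(Z_3+\ell Z_2+\tfrac{\ell^2}2Z_1\big)+\lambda_4\big(Y_3+\ell Y_2+\tfrac{\ell^2}2Y_1\big)\Big).$$
In particular $M_n^*$ has rational entries.
\end{lem}

The substitution $x=1/(4+s')$ in (\ref{Gamma}) gives
$$\Gamma(u,X-\ell(u))=\frac{4+s}{Q(s)}\int_0^sxP\big(x,X+\ell(x)-\ell(u)\big)\frac{ds'}{Q(s')}.$$
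We have $x/(1-x)=1/(s'+3)$ and $-\frac{d}{ds}\ell(u)=\frac1{(s+3)(s+4)}=\frac{s}{(s+3)Q^2}$. Differentiating in $s$, we see by induction that
$$Q(s)Y_m(s)=\int_0^s\frac{(\ell(x)-\ell(u))^{m-1}}{(m-1)!}\frac{ds'}{Q(s')}.$$
The same holds for $Z_m$, with an additional factor $1/(s'+3)$ in the integral. The lemma follows on expanding in powers of $X$.

\section{Denominators of the minors}\label{s2}

\begin{prop}\label{P1}
Every non-zero minor $D$ of $M_n^*$ satisfies $\log|D|\geqslant-(d+o(1))n^2$, where
$$d=\tfrac{43}{21}+\tfrac14\log3<2.323\ \text{ in case {\rm I}},\qquad
d=\tfrac{43}{21}+\tfrac12\log3<2.597\ \text{ in case {\rm II}}.$$
\end{prop}

By the product formula, it suffices to bound $\sum_p\log|D|_p$ from above. We do this in the next two subsections.

\subsection{The primes different from $3$}

The integer $(2i+1)\binom{2i}i$ is the inverse of $\int_0^1x^i(1-x)^idx$, hence divides ${\rm lcm}(1,\ldots,2i+1)$. By (\ref{Icoef}) we have, for every prime $p$,
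\begin{equation}\label{Ip}
|(\I f)_i|_p\leqslant2(2i+1)\max_{l\leqslant i}|f_l|_p.
\end{equation}
For $p\neq3$ and $n\geqslant2$, Lemma \ref{L1} then gives $|k^*_{j,i}|_p\leqslant n^C$ for $j,i<n$. The primes $p\neq3$ with $p^2\leqslant2n$ therefore contribute $O(n^{3/2}\log n)$. For the others, put
$$(a_1,b_1)=(1,\tfrac52),\qquad(a_2,b_2)=(2,\tfrac32),\qquad(a_3,b_3)=(2,\tfrac12).$$

\begin{lem}\label{L2}
Assume that $p\geqslant5$, $p^2>2n$ and $j,i<n$. Then $-v_p(k^*_{j,i})$ is at most the number of $l\in\{1,2,3\}$ such that $j\geqslant a_lp$ or $i+\frac12\geqslant b_lp$.
\end{lem}

Let $r_l(j)$ be the indicator of the condition $j\geqslant a_lp$, and $r'_l(i)$ that of $i+\frac12\geqslant b_lp$. We say that a series has {\it loss} at most a given function of the indices if this function bounds $-v_p$ of its coefficients of indices $<n$. A non-decreasing bound for the loss is preserved under multiplication by a $p$-integral series.

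The loss of $\ell$ is at most $r_1$. The coefficient of $t^j$ in $\ell^2/2$ is $\frac1j(1+\ldots+\frac1{j-1})$, so the loss of $\ell^2/2$ is at most $r_1+r_2$. This coefficient is moreover $p$-integral for $j=p$, since $1+\ldots+\frac1{p-1}\equiv0\pmod p$. Hence the coefficient of $t^{j-1}$ in $P(t,\ell(t))/\sqrt{1-4t}$ has valuation $\geqslant0$ for $j\leqslant p$, valuation $\geqslant-1$ for $j<2p$, and valuation $\geqslant-2$ for all $j<n$. By (\ref{Gstar}), the loss of $G^*$ is at most $r_1+r_2+r_3$.

Let $N(i)$ be the number of odd multiples of $p$ in $[1,2i+1]$. The operator $\I$ multiplies by $(s+4)^{-1/2}$, divides the coefficient of $s^i$ by $i+\frac12$, and multiplies again by $(s+4)^{-1/2}$. When $p$ divides $2i+1$, we have $N(i)=N(i-1)+1$. Because of the factor $s$ in their definition, $Y_m$ and $Z_m$ therefore have loss at most $\min(m,N)$, by induction on $m$. For $m=1,2,3$ this is $r'_3$, $r'_2+r'_3$ and $r'_1+r'_2+r'_3$ respectively.

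Each term in Lemma \ref{L1} thus has loss at most $\sum_l\max(r_l,r'_l)$. This proves Lemma \ref{L2}.

\medskip
A term in the expansion of $D$ uses each row and each column at most once. Consequently
$$-v_p(D)\leqslant\sum_{l=1}^3\min\Big(n,\ (n-a_lp)_++(n+\tfrac12-b_lp)_+\Big),$$
which is $0$ for $p>2n$. We have
\begin{equation}\label{int}
\int_0^\infty\min\big(1,(1-ax)_++(1-bx)_+\big)\,dx=\frac1{2a}+\frac1{2b}-\frac1{2(a+b)}.
\end{equation}
For our three pairs the values are $\frac{39}{70}$, $\frac{37}{84}$ and $\frac{21}{20}$, with sum $\frac{43}{21}$. The prime number theorem gives
$$\sum_{p\neq3}\log|D|_p\leqslant\big(\tfrac{43}{21}+o(1)\big)n^2.$$

\subsection{The prime $3$}

By (\ref{Ip}) and Lemma \ref{L1}, we have $|k^*_{j,i}|_3\leqslant n^C3^i$ for $j,i<n$. Hence $|D|_3\leqslant n^{Cn}3^{n^2/2}$, which proves Proposition \ref{P1} in case II. In case I we need the following fact.

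\begin{lem}\label{L3}
We have $Y_1(-3)=0$ in ${\bf Q}_3$.
\end{lem}

Put $s=r^2$ and $Q=2r(1+r^2/4)^{1/2}\in r{\bf Z}_3[[r]]$. By differentiation, we find the identity $QY_1=\log(1+(s+Q)/2)$ of formal series in $r$. We may evaluate it $3$-adically at $r=\sqrt{-3}$. There $Q^2=-3$, so $1+(s+Q)/2$ is a cube root of unity. Its $3$-adic logarithm is $0$, whence the lemma.

\medskip
Let $\mathcal R$ be the ring of the series $f\in{\bf Q}_3[[s]]$ for which $|f_i|_3$ is bounded by a polynomial in $i$. It is stable under $\I$, by (\ref{Ip}). If $f\in\mathcal R$, then $(f-f(-3))/(s+3)\in\mathcal R$, since its coefficient of index $i$ is $\sum_{l>i}(-3)^{l-i-1}f_l$. We have $Y_1\in\mathcal R$. Lemma \ref{L3} gives $Y_2\in\mathcal R$, and then $Y_3\in\mathcal R+{\bf Q}_3Z_1$.

In case I, it follows that
$$k^*(t,s)=k'(t,s)+\frac{E(s)}{1-4t-st},$$
where $|k'_{j,i}|_3\leqslant n^C$ and $|E_i|_3\leqslant n^C3^i$ for $j,i<n$. We multiply by $1-4t$ and take $T=t/(1-4t)$ as a new variable. This multiplies $M_n^*$ on the left by an element of ${\rm GL}_n({\bf Z})$, so it does not change the largest $3$-adic absolute value of the minors of a given order. The second term becomes $E(s)/(1-sT)$. The entry $(j,i)$ of the new matrix therefore has absolute value at most $n^C3^{(i-j)_+}$.

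Consider a set of pairs $(j,i)$ with distinct rows and distinct columns. For each $r$, at most $\min(r,n-r)$ of them satisfy $j<r\leqslant i$. Hence $\sum(i-j)_+\leqslant\sum_{r=1}^{n-1}\min(r,n-r)\leqslant n^2/4$. We obtain $|D|_3\leqslant n^{Cn}3^{n^2/4}$, and Proposition \ref{P1} is proved.

\section{The rank of the matrix $M_n^*$}\label{s3}

\begin{lem}\label{L4}
The function $G^*$ does not belong to ${\bf C}(t)[\ell]$.
\end{lem}

The function $G^*$ satisfies (\ref{ode}) with $X=0$, and $\ell$ is transcendental over ${\bf C}(t)$. Suppose that $G^*$ is a polynomial in $\ell$, with leading coefficient $R\in{\bf C}(t)$. Then $(1-4t)R'-2R$ is not $0$, because $(1-4t)^{-1/2}$ is not rational. It is therefore the leading coefficient of $-P(t,X)$, which has a simple pole at $0$ or at $1$. But at these points $(1-4t)R'-2R$ is either regular or has a pole of order at least $2$. This contradiction proves the lemma.

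\begin{prop}\label{P2}
The rank of $M_n^*$ is at least $n-19$.
\end{prop}

Let $e\geqslant1$ be the corank. There is a non-zero vector $(c_i)$ in the kernel such that $c_i=0$ for $i>n-e$. For a series $f=\sum f_is^i$, write $\langle f\rangle=\sum c_if_i$. For $X\in{\bf C}$ and a solution $\gamma$ of (\ref{ode}) near $t=\frac18$, put
$$f_{X,\gamma}(t)=\Big\langle\frac{\gamma(t)-\Gamma(u,\ell(t)+X-\ell(u))}{1-4t-st}\Big\rangle.$$
This is a linear form in the vector $(1,\ell+X,(\ell+X)^2,\gamma)$, whose coefficients do not depend on $X$ or $\gamma$. They are linear combinations of the functions $t^i/(1-4t)^{i+1}$ with $i\leqslant n-e$. The coefficient $R$ of $\gamma$ is not $0$.

These vectors span a space of dimension $4$. It is stable under analytic continuation, and the monodromy acts on it by triangular matrices with diagonal $(1,1,1,\pm1)$. Let $\mathcal U$ be the span of the $f_{X,\gamma}$, which is a quotient of this space, and let $W\neq0$ be the Wronskian of a basis of $\mathcal U$. Then $W^2$ is single-valued with moderate growth, so it is a rational function. The sum of the orders of $W$ on the Riemann sphere is therefore $0$.

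Each term of $W$ involves at most $0+1+2+3=6$ derivations. We bound the orders from below as follows.
\begin{itemize}
\item At $0$, the elements of $\mathcal U$ grow at most like a power of a logarithm. One of them, $f_{0,G^*}=\langle k^*\rangle$, is $O(t^n)$, and it is non-zero by Lemma \ref{L4}. The order is at least $n-6$.
\item At $1$, the growth is again logarithmic, so the order is at least $-6$.
\item At $\frac14$, the functions $f_{X,\Gamma(\cdot,X)}$ are holomorphic, since their numerator vanishes for $t=u$. Together with $R/\sqrt{1-4t}$, they span $\mathcal U$. The order is at least $-(n-e+\frac32)-6$.
\item At the other points the order is non-negative. At $\infty$, this holds because the elements of $\mathcal U$ tend to $0$.
\end{itemize}
Adding up, we get $e\leqslant19+\frac12$, as required.

\section{Upper bounds for the minors of $M_n$}\label{s4}

\begin{prop}\label{P3}
Put $c=2.329$ in case {\rm I} and $c=2.628$ in case {\rm II}. For $n$ larger than an absolute constant, every minor $D$ of order $m$ of $M_n$ satisfies
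$$|D|\leqslant H^n\exp\big(-cn^2+Cn(n-m)\big).$$
\end{prop}

We treat case II in Section \ref{s41}, and case I in Sections \ref{s42} to \ref{s46}.

\subsection{Case II}\label{s41}

The functions $t=4v/(1+v)^2$ and $u=1-\frac34\big(\frac{1-w}{1+w}\big)^2$ map the unit disc onto $\Omega_+$. In case II, $-uK(t,u)$ is thus holomorphic for $|v|<1$ and $|w|<1$. Let $\widetilde M_n$ be the $n\times n$ matrix of its first Taylor coefficients in $(v,w)$. By Cauchy's inequalities, the minors of $\widetilde M_n$ are at most $H^ne^{o(n^2)}$ in absolute value.

We have $t=4v+\ldots$ and $s=-48w+\ldots$. Hence $\widetilde M_n=T_1M_nT_2$, where $T_1,T_2$ are triangular with entries bounded by $C^n$, and $|\det T_1\det T_2|=192^{n(n-1)/2}$. By Jacobi's formula, a minor of order $m$ of $T_l^{-1}$ is, up to sign, a minor of order $n-m$ of $T_l$ divided by $\det T_l$. The Cauchy--Binet formula then gives
$$|D|\leqslant H^n\,192^{-n^2/2}\exp\big(Cn(n-m)+o(n^2)\big).$$
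Since $\frac12\log192=2.6287\ldots$, this proves the proposition in case II.

\subsection{Four auxiliary functions}\label{s42}

In case I, the kernel is also singular at $u=0$, and we need a finer argument. We begin with the test functions which it uses. Put
$$a=\sin\frac\pi{12},\qquad b=1-a,\qquad\omega_0=\frac{1-2a}{\sqrt2},\qquad\kappa=1-2a^2=\frac{\sqrt3}2.$$
Note that $b^2-\omega_0^2=\kappa/2$. Write $b=\frac{\omega_0}2(\vartheta_0+\vartheta_0^{-1})$ with $0<\vartheta_0<1$. For $\omega=\frac{\omega_0}2(\vartheta+\vartheta^{-1})$ with $|\vartheta|\geqslant1$, set
$$\delta_0(\omega)=\log\Big|\frac{\vartheta+\vartheta_0}{\vartheta-\vartheta_0}\Big|.$$
This function is odd and continuous on the sphere, and it has the sign of ${\rm Re}\,\omega$. It is harmonic outside $[-\omega_0,\omega_0]$, and equals $\frac12\log\frac{b+\omega}{b-\omega}$ on this segment. For ${\rm Re}\,\omega\geqslant0$, we have
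\begin{equation}\label{Theta}
\Theta(\omega):=\frac12\log\Big|\frac{\omega+b}{\omega-b}\Big|-\delta_0(\omega)=\frac12\log\Big|\frac{1+q}{1-q}\Big|,\qquad q=\sqrt{\frac{\omega^2-\omega_0^2}{b^2-\omega_0^2}}.
\end{equation}
Indeed, both sides are half of the Green function, with pole $b$, of the right half-plane slit along $[0,\omega_0]$. Here and below, square roots have non-negative real part.

Define $\delta(w)=\delta_0(w-a/w)$ for $|w|^2\geqslant a$, and $\delta(w)=0$ otherwise. This function is continuous, since $w-a/w$ is imaginary when $|w|^2=a$. Put
$$F_0(w)=\log\Big|\frac{w-1}{w-a}\Big|,\qquad F=F_0+\delta.$$
For ${\rm Re}\,w\geqslant0$ and $\omega=w-a/w$, we have
\begin{equation}\label{odd}
\frac{F(-w)-F(w)}2=
\begin{cases}\Theta(\omega)\geqslant0&\text{if }|w|^2\geqslant a,\\[2pt]
\frac12\log\big|\frac{\omega+b}{\omega-b}\big|\leqslant0&\text{if }|w|^2\leqslant a.\end{cases}
\end{equation}

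The four solutions of $4w^2(1-w^2)=t$ are $\pm w_1$ and $\pm w_2$, where
$$r=\sqrt{1-t},\qquad w_1=\sqrt{(1+r)/2},\qquad w_2=\sqrt{(1-r)/2}.$$
We define functions of $t$ by
$$A=F(w_1),\qquad B=F(w_2),\qquad U=F(-w_2),\qquad V=F(-w_1)-h,$$
where $h=h_0(|r|)\cos(\arg r)$ and
$$h_0(x)=\big(x^{1/2}-\tfrac85x\big)_+\ \text{ for }x\leqslant1,\qquad h_0(x)=\big(x^{-1/2}-\tfrac43x^{-1}\big)_+\ \text{ for }x\geqslant1.$$
As $F(\overline w)=F(w)$, these four functions are continuous on the sphere, apart from two logarithmic singularities:
\begin{equation}\label{sing}
A=\log|t|+A_0+O(|t|),\qquad B=-\log|t-\tfrac14|+B_0+O(|t-\tfrac14|).
\end{equation}

Let $\mathcal O$ be the set of $t$ such that $|w_2|^2<a$. It is a Jordan domain with analytic boundary, relatively compact in $\Omega_+$. It contains $[0,t_*)$, where $t_*=4ab>\frac14$. Put
$$\Sigma_0=I_-\cup\partial\mathcal O\cup[t_*,1],\qquad\Sigma=\Sigma_0\cup I_+.$$

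\begin{lem}\label{L5}
{\rm a)} On $I_+$, we have $A=B\leqslant U=V$.

{\rm b)} On $\Sigma_0$, we have $U=B$.

{\rm c)} On $\Sigma_0\cup[0,1]$, we have $V\leqslant U\leqslant B$.
\end{lem}

On $I_+$ we have $w_1=\overline{w_2}$, $|w_2|^2\geqslant\frac12>a$ and $h=0$, so a) follows from (\ref{odd}). On $\Sigma_0-\{0\}$, the number $w_2-a/w_2$ is imaginary or belongs to $[0,\omega_0]$, which gives b). Formula (\ref{odd}) also gives $U\leqslant B$ on $\mathcal O$.

It remains to prove $V\leqslant U$. We use the identity $a|w+1|^2-|w+a|^2=b(a-|w|^2)$, together with $|w_1|^2>a$, $\delta(-w_1)\leqslant0$ and $h\geqslant0$. They show that $V\leqslant-\frac12\log a\leqslant U$ on the closure of $\mathcal O$.

Now let $t\in[t_*,1]$ or $t<0$, so that $0\leqslant r\leqslant1-2a<\kappa$ or $r>1$. Put $\tau=\min(r,1/r)^{1/2}$. The even part of $F$ is $\frac12\log|(w^2-1)/(w^2-a^2)|$, and its odd part vanishes at $w_2$, by b). Hence
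$$F(-w_1)-U=\frac12\log\Big|\frac{(1-r)(\kappa-r)}{(1+r)(\kappa+r)}\Big|+\Theta(w_1-a/w_1).$$
At $\omega=w_1-a/w_1$, the number $q$ of (\ref{Theta}) satisfies
$$q^2=r\,\frac{1-4a^2/(1+r)}{1-2a^2}.$$
Thus $q^2\leqslant r$ if $r<1$ and $q^2\geqslant r$ if $r>1$. In both cases $\Theta\leqslant\artanh\tau$. For $0\leqslant\tau<1$, we have
$$\artanh\tau-\artanh\tau^2=\log(1+\tau)-\tfrac12\log(1+\tau^2)\leqslant\tau-\tfrac12\tau^2,$$
because $\log(1+\tau)\leqslant\tau-\frac{\tau^2}2+\frac{\tau^3}3$ and $\frac12\log(1+\tau^2)\geqslant\frac{\tau^2}2\log2\geqslant\frac{\tau^3}3$. Using $\artanh x\geqslant x$ for the factor involving $\kappa$, we get
$$F(-w_1)-U\leqslant\begin{cases}\tau-(\frac12+\kappa^{-1})\tau^2&\text{if }r<1,\\ \tau-(\frac12+\kappa)\tau^2&\text{if }r>1.\end{cases}$$
Since $\frac12+\kappa^{-1}>\frac85$ and $\frac12+\kappa>\frac43$, this is at most $h$. The lemma follows.

\subsection{Their Dirichlet integrals}

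Write $\Dir(f)=\frac1{4\pi}\int|\nabla f|^2$. With the notations of (\ref{sing}), put $A^\rho=\max(A,A_0+\log\rho)$ and $B^\rho=\min(B,B_0-\log\rho)$.

\begin{lem}\label{L6}
When $\rho$ tends to $0$, the quantity
$$J_\rho=A_0-B_0+\log\rho+\Dir(A^\rho)+\Dir(B^\rho)+\Dir(U)+\Dir(V)$$
tends to
$$J=-\frac12\log\big(32\sqrt3\,ab^2\big)+\frac14\log\frac{4b^2}{\sqrt3}+\frac{61}{2048}.$$
We have $\log4-J>2.3292$.
\end{lem}

First omit $\delta$ and $h$. By conformal invariance, the four integrals add up to that of the truncation of $F_0$ over the $w$-sphere. This is half of the difference between the two levels of truncation, so $J_\rho=\frac12(A_0-B_0)$. The derivative of $4w^2(1-w^2)$ is $-8$ at $w=1$ and $4\sqrt3\,a$ at $w=a$. Hence $A_0=-\log(8b)$ and $B_0=\log(4\sqrt3\,ab)$ in this situation. This gives the first term of $J$.

Next add $\delta$. The constant $A_0-B_0$ increases by $\delta(1)-\delta(a)$. By Green's formula, the cross term $\frac1{2\pi}\int\nabla F_0\cdot\nabla\delta$ is the opposite of this number. The limit therefore increases by $\Dir(\delta)=\Dir(\delta_0)$. Since $\delta_0=2\,{\rm Re}\sum_{l\ \rm odd}(\vartheta_0/\vartheta)^l/l$, we have
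$$\Dir(\delta_0)=\sum_{l\ \rm odd}\frac{\vartheta_0^{2l}}l=\frac14\log\frac{b^2}{b^2-\omega_0^2},$$
which is the second term.

Finally, $F(-w_1)$ is harmonic on $\Omega_+$ with finite Dirichlet integral, and $h$ vanishes on the boundary of $\Omega_+$. Subtracting $h$ therefore adds $\Dir(h)$. Polar coordinates in the half-plane ${\rm Re}\,r>0$ give
$$\Dir(h)=\frac18\int_0^\infty\big(x^2h_0'(x)^2+h_0(x)^2\big)\frac{dx}x.$$
A piece $(\tau-\mu\tau^2)_+$ of $h_0$, with $\tau=x^{\pm1/2}$, contributes
$$\frac14\int_0^{1/\mu}\Big(\big(\tfrac\tau2-\mu\tau^2\big)^2+(\tau-\mu\tau^2)^2\Big)\frac{d\tau}\tau=\frac1{32\mu^2}.$$
The values $\mu=\frac85$ and $\mu=\frac43$ give $\frac{25}{2048}+\frac{36}{2048}$.

Numerically, $32\sqrt3\,ab^2=7.880528\ldots$ and $4b^2/\sqrt3=1.268667\ldots$. Hence
$$J<-1.03219+0.05950+0.02979=-0.94290.$$
More precisely $J=-0.94292\ldots$, and $\log4=1.38629\ldots$. This proves the lemma.

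\medskip
We rearrange our functions by setting
$$f_1=A,\quad f_2=\min(B,U,V),\quad f_3=\max(\min(B,U),V),\quad f_4=\max(B,U).$$
At each point, the $f_l$ are a permutation of $A,B,U,V$, so the sum of the squares of the gradients is unchanged almost everywhere. Put $\psi=\min(B,U)-V$, a continuous function on the sphere. Lemma \ref{L5} gives
\begin{equation}\label{ineq}
f_2\leqslant f_1\text{ on }I_+,\qquad f_3-f_2=|\psi|,\qquad f_4\leqslant f_3\text{ on }\Sigma,
\end{equation}
\begin{equation}\label{psi}
\psi\geqslant0\text{ on }\Sigma_0\cup[0,1],\qquad\psi\leqslant0\text{ on }I_+.
\end{equation}

\subsection{An integral representation of the kernel}

\begin{lem}\label{L7}
Let $\varepsilon>0$. There exist a set $S\subset{\bf C}-\{1\}$ and complex measures $\nu_1$ on $S$ and $\nu_2$ on $\Sigma$ such that, for $(t,u)$ near $(0,\frac14)$,
\begin{equation}\label{chain}
K(t,u)=\int_1^\infty\!\!\int_S\int_\Sigma\frac{d\nu_2(y)\,d\nu_1(z)\,dx}{(x-t)(x-z)(z-y)(y-u)}.
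\end{equation}
They have the following properties, where $c_\varepsilon,C_\varepsilon>0$ depend only on $\varepsilon$:

{\rm(i)} $|\psi|\leqslant\varepsilon$ on $S$;

{\rm(ii)} $|z-y|\geqslant c_\varepsilon\max(|1-z|,|1-y|)$ for $z\in S$ and $y\in\Sigma$;

{\rm(iii)} the density of $|\nu_1|$ with respect to area is at most $C_\varepsilon/|1-z|$, and that of $|\nu_2|$ with respect to arc length is at most $CH\Lambda(y)^3$.
\end{lem}

Put $\ell_+(y)=-\log(y-1)$ on ${\bf C}-(-\infty,1]$. For $\pm{\rm Im}\,y>0$ we have $\ell(y)=\ell_+(y)\pm\pi i$. The proof has three steps.

\medskip\noindent Step 1: {\it The variable $x$.}

For $x>1$, put $g(x)=(G(x+i0)-G(x-i0))/(2\pi i)$. By Section \ref{s12}, $g$ extends holomorphically to ${\bf C}-(-\infty,1]$. As a function of $t$, $K$ grows at most like a power of a logarithm at $1$, and is $O(\Lambda^3/|t|)$ at infinity. Cauchy's formula gives
$$K(t,u)=\int_1^\infty\frac{\varphi_x(u)}{x-t}\,dx,\qquad
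\varphi_x(u)=\frac{g(x)-\Gamma_1(u)-(\ell_+(x)-\ell(u))\Gamma_2(u)}{x-u}.$$

\medskip\noindent Step 2: {\it The variable $y$.}

The complement of $\Sigma$ has three components: $\mathcal O-I_-$, and the parts of the half-planes $\pm{\rm Im}\,y>0$ exterior to $\mathcal O$. Define $\beta=\Gamma_2$ on the first, and $\beta=\pm(\Gamma_1-g)/(\pi i)$ on the other two. We extend $\varphi_x$ from the first component to all three by
$$\widetilde\varphi_x(y)=\frac{g(x)-\Gamma_1(y)-(\ell_+(x)-\ell(y))\beta(y)}{x-y}.$$
On the two exterior components, the choice of $\beta$ gives
$$\widetilde\varphi_x(y)=\frac{g(x)-g(y)-(\ell_+(x)-\ell_+(y))\beta(y)}{x-y}.$$
In particular $\widetilde\varphi_x$ is bounded near $y=x$.

The functions $\Gamma_1,\ell$ have no jump across $\Sigma_0$, and $g,\ell_+$ have none across $I_+$. Define $\widetilde\ell=\ell$ on $\Sigma_0-\{1\}$ and $\widetilde\ell=\ell_+$ on $I_+-\{1\}$. The jump of $\widetilde\varphi_x$ across $\Sigma$ is then that of $\beta$, multiplied by $-(\widetilde\ell(x)-\widetilde\ell(y))/(x-y)$. Moreover $\widetilde\varphi_x$ is $O(\Lambda^4)$ at $0$ and $1$, and $O(\Lambda^4/|y|)$ at infinity. Applying Cauchy's formula to the three components, we get
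$$\varphi_x(u)=\int_\Sigma\frac{\widetilde\ell(x)-\widetilde\ell(y)}{x-y}\,\frac{d\nu_2(y)}{y-u}.$$
Here $d\nu_2$ is, up to sign, the jump of $\beta$ times $dy/(2\pi i)$. It does not depend on $x$, and it satisfies (iii) by Section \ref{s12}.

\medskip\noindent Step 3: {\it The variable $z$.}

Endow ${\bf C}-\{1\}$ with the flat metric $|dz|/|1-z|$, for which $\psi$ is uniformly continuous. The sets $\Sigma_0\cup[0,1]$ and $I_+$, with the point $1$ removed, are at a positive distance from each other. By (\ref{psi}), the same is true of
$$E_0=\Sigma_0\cup[0,1]\cup\{\psi\geqslant\varepsilon\}\quad\text{and}\quad E_1=I_+\cup\{\psi\leqslant-\varepsilon\}.$$
Choose a smooth function $\theta$ with values in $[0,1]$ and bounded gradient, equal to $0$ on a uniform neighbourhood of $E_0$ and to $1$ on a uniform neighbourhood of $E_1$. The support $S$ of its gradient satisfies (i) and (ii).

The formula $\widetilde\ell(z)=\ell(z)-\pi i\,{\rm sgn}({\rm Im}\,z)\,\theta(z)$ extends $\widetilde\ell$ to a smooth function on ${\bf C}-\{1\}$, holomorphic outside $S$. The Cauchy--Pompeiu formula, applied in the variable $y$, gives
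$$\frac{\widetilde\ell(x)-\widetilde\ell(y)}{x-y}=\int_S\frac{d\nu_1(z)}{(x-z)(z-y)},$$
where $\nu_1$ has density $\pi^{-1}\partial\widetilde\ell/\partial\overline z$. There are no boundary terms at $1$ or $\infty$, since $\widetilde\ell$ grows logarithmically. This measure satisfies (iii), and the lemma is proved.

\medskip
The integral (\ref{chain}) converges absolutely, by the case $m=1$ of (\ref{trivial}) below.

\subsection{An electrostatic inequality}

The next lemma is a form of Onsager's argument \cite{On}.

\begin{lem}\label{L8}
Let $z_1,\ldots,z_N$ be distinct points of $\bf C$, carrying real charges $e_j$ with sum $0$. Let $r_j>0$ be radii such that the discs $|z-z_j|\leqslant r_j$ and $|z-z_l|\leqslant r_l$ are disjoint whenever $e_je_l<0$. Let $f$ be a continuous real function on the sphere with $\Dir(f)<\infty$, and let $\overline f_j$ be its mean on the circle $|z-z_j|=r_j$. Then
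$$\sum_{j<l}e_je_l\log|z_j-z_l|\leqslant-\frac12\sum_je_j^2\log r_j+\sum_je_j\overline f_j+\Dir(f).$$
\end{lem}

Spread each charge uniformly on its circle. Let $\nu$ be the resulting measure and $\Phi(z)=-\int\log|z-z'|\,d\nu(z')$ its potential. The mean of $\log|z-z'|$ over two of the circles is at least $\log|z_j-z_l|$, with equality when the discs are disjoint. As $\nu$ has total mass $0$, we get
$$\sum_{j<l}e_je_l\log|z_j-z_l|+\frac12\sum_je_j^2\log r_j\leqslant-\frac12\int\Phi\,d\nu=-\Dir(\Phi).$$
On the other hand, $\int f\,d\nu=\frac1{2\pi}\int\nabla f\cdot\nabla\Phi\geqslant-\Dir(\Phi)-\Dir(f)$. The lemma follows.

\subsection{Case I}\label{s46}

Fix $0<\varepsilon<1$ and apply Lemma \ref{L7}. Since $u/(y-u)=1/(4y-1+sy)$, we have
$$k_{j,i}=-\iiint\frac1{x^{j+1}}\,\frac1{x-z}\,\frac1{z-y}\,\frac{(-y)^i}{(4y-1)^{i+1}}\,d\nu_2(y)\,d\nu_1(z)\,dx.$$
We apply Andr\'eief's identity (the integral form of the Cauchy--Binet formula) three times. It expresses $\pm(m!)^3D$ as the integral, over $I_+^m\times S^m\times\Sigma^m$, of
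$$\det\big(x_l^{-j-1}\big)\ \det\Big(\frac1{x_l-z_{l'}}\Big)\ \det\Big(\frac1{z_l-y_{l'}}\Big)\ \det\Big(\frac{y_l^i}{(4y_l-1)^{i+1}}\Big),$$
where $j$ runs over the rows of the minor and $i$ over its columns.

Let $\Delta$ denote the Vandermonde determinant. A determinant $\det(v_l^j)$ of order $m$ with exponents $j<n$ is, up to sign, a coefficient of $\Delta(v_1,\ldots,v_n)$, viewed as a polynomial in $v_{m+1},\ldots,v_n$. If $v_1,\ldots,v_m$ are bounded, Cauchy's inequalities bound it by $e^{Cn(n-m)}|\Delta(v_1,\ldots,v_m)|$. We apply this to $v_l=1/x_l$ and to $v_l=y_l/(4y_l-1)$. The absolute value of the integrand is then at most $e^{Cn(n-m)}4^{-m^2}\Pi$, where
$$\Pi=\frac{|\Delta(x)|}{\prod|x_l|^m}\cdot
\frac{|\Delta(x)\Delta(z)|}{\prod|x_l-z_{l'}|}\cdot
\frac{|\Delta(z)\Delta(y)|}{\prod|z_l-y_{l'}|}\cdot
\frac{|\Delta(y)|}{\prod|y_l-\frac14|^m}.$$
We give two bounds for $\Pi$. In them, $v$ runs over the $3m$ points $x_l,z_l,y_l$.

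\medskip\noindent{\it First bound.} Choose $\rho$ small, and replace $A,B$ by $A^\rho,B^\rho$ in the $f_l$. This only changes $f_1$ near $0$ and $f_4$ near $\frac14$, so (\ref{ineq}) remains true. We apply Lemma \ref{L8} to the four factors of $\Pi$, with the following data.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
factor&charge $+1$&negative charges&function\\ \hline
1&at each $x_l$&$-m$ at $0$&$-mf_1$\\
2&at each $x_l$&$-1$ at each $z_l$&$mf_2$\\
3&at each $z_l$&$-1$ at each $y_l$&$mf_3$\\
4&at each $y_l$&$-m$ at $1/4$&$mf_4$\\ \hline
\end{tabular}
\end{center}
The two charges $-m$ are given the radius $\rho$, and each point $v$ the radius $\eta|1-v|$. For $\eta$ small enough in terms of $\varepsilon$ and $\rho$, the required discs are disjoint, by (ii). By uniform continuity on the sphere, the means of the $f_l$ around $v$ then also differ from their values at $v$ by at most $\varepsilon$. The mean of $f_1$ around $0$ is $A_0+\log\rho+O(\rho)$, and that of $f_4$ around $\frac14$ is $B_0-\log\rho+O(\rho)$.

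Adding the four inequalities, we obtain
\begin{align*}
\log\Pi\leqslant{}&\big(J_\rho+O(\rho)+6\varepsilon\big)m^2-\sum_v\log(\eta|1-v|)\\
&+m\sum_l\big((f_2-f_1)(x_l)+(f_3-f_2)(z_l)+(f_4-f_3)(y_l)\big).
\end{align*}
By (\ref{ineq}) and (i), the second line is at most $\varepsilon m^2$. For $\rho$ small enough, Lemma \ref{L6} gives
\begin{equation}\label{sharp}
\Pi\leqslant\eta^{-3m}e^{(J+8\varepsilon)m^2}\prod_v|1-v|^{-1}.
\end{equation}

\medskip\noindent{\it Second bound.} The right-hand side of (\ref{sharp}) just fails to be integrable, so we also need a crude estimate. Put $L(v)=\log|1-v|$. The first and last factors of $\Pi$ have a product at most
$$e^{Cm^2}\prod_lx_l^{-1}|y_l-\tfrac14|^{-1}.$$
Each factor of the last product is at most $C\min(1,|1-v|^{-1})=C|1-v|^{-1/2}e^{-|L(v)|/2}$, where $v$ is the point concerned. By (ii), each entry of the two Cauchy determinants satisfies
$$|v-z|^{-1}\leqslant c_\varepsilon^{-1}|1-v|^{-1/2}|1-z|^{-1/2}e^{-|L(v)-L(z)|/2}.$$
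We expand these determinants and use $|L(z)|\leqslant|L(x)|+|L(x)-L(z)|$. This gives
\begin{equation}\label{trivial}
\Pi\leqslant c_\varepsilon^{-2m}e^{Cm^2}\prod_v|1-v|^{-1}e^{-|L(v)|/4}.
\end{equation}

\medskip
We now take the geometric mean of (\ref{sharp}) and (\ref{trivial}), with weights $1-\varepsilon$ and $\varepsilon$. By (iii), the function $|1-v|^{-1}e^{-\varepsilon|L(v)|/4}$ has integral $O_\varepsilon(1)$ for $dx$ and for $|\nu_1|$, and $O_\varepsilon(H)$ for $|\nu_2|$. Therefore
$$|D|\leqslant H^m\exp\Big((J-\log4+C\varepsilon)m^2+O_\varepsilon(m)+Cn(n-m)\Big).$$
We have $\log4-J>2.3292$ and $m^2\geqslant n^2-2n(n-m)$. A sufficiently small fixed $\varepsilon$ now gives Proposition \ref{P3} in case I.

\section{Proof of the theorems}\label{s5}

Theorem \ref{T1} corresponds to case I and Theorem \ref{T2} to case II; linear combinations with $\lambda_1=\ldots=\lambda_4=0$ need no discussion. In both cases, the constants of Propositions \ref{P1} and \ref{P3} satisfy $c-d>0.006$.

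Let $n$ be large. By Proposition \ref{P2}, $M_n^*$ has a non-zero minor $D^*$ of order $m\geqslant n-19$. Write $M_n^*=M_n+(M_n^*-M_n)$. Then $D^*$ is a signed sum of at most $4^n$ products of a minor of order $m-r$ of $M_n$ by a minor of order $r$ of $M_n^*-M_n$. The second minor is at most $(nC^n|\lambda_0+\xi|)^r$ in absolute value. By Proposition \ref{P3}, there is an absolute constant $C_1$ such that
$$|D^*|\leqslant H^ne^{-cn^2+C_1n}\max_{0\leqslant r\leqslant m}\big(e^{C_1n}|\lambda_0+\xi|\big)^r.$$
Suppose that $|\lambda_0+\xi|\leqslant e^{-C_1n}$. The maximum is then $1$, and Proposition \ref{P1} gives
$$(c-d-o(1))\,n\leqslant\log H+C_1.$$
This is false for $n=\lceil C_2\log H\rceil$, if the absolute constant $C_2$ is large enough. For this $n$ we therefore have
$$|\lambda_0+\xi|>e^{-C_1n}\geqslant H^{-C}.$$
Theorems \ref{T1} and \ref{T2} are proved.

\medskip
{\it Remark.-} A similar kernel can be attached to $\sigma(3)$, with ${\rm Li}_2$ in place of $\ell^2/2$. But $p^2$ occurs in the denominators of ${\rm Li}_2$ from the index $p$ on, whereas for $\ell^2/2$ it first occurs at the index $2p$. All the $a_l$ in Lemma \ref{L2} then become $1$, and (\ref{int}) gives $\frac{33}{14}$ instead of $\frac{43}{21}$. This loss is much larger than our margin. The irrationality of $\sigma(3)$, and with it the linear independence of $1,\sigma(3),\sigma(2,1)$, remains open.

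\end{document}
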